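\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{exa}[equation]{Example}
\numberwithin{equation}{section}

\def\a{\alpha}\def\b{\beta}\def\g{\gamma}\def\d{\delta}
\def\e{\epsilon}\def\ka{\kappa}\def\la{\lambda}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}
\def\abd#1{\partial_{\mathrm{A}}#1}\def\acl#1{\overline{#1}_{\mathrm{A}}}
\def\bbd#1{\partial_{\mathrm{B}}#1}\def\bcl#1{\overline{#1}_{\mathrm{B}}}
\def\bP{\overline{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[The boundary of an asymptotically CAT(0) space]
{The boundary at infinity of an asymptotically CAT(0) space}
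\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Buckley--Falk boundary of rough CAT(0) spaces to every metric
space whose asymptotic cones are all CAT(0). No rate of convergence is
assumed, and the space need not be proper, complete, or a length space. The
resulting bordification is metrizable, and its boundary is invariant under
rough isometries. For a proper space, the boundary compactifies a Rips
complex to a space of trivial shape. It follows that torsion-free
asymptotically CAT(0) groups satisfy the Novikov conjecture.
\end{abstract}

\subjclass[2020]{Primary 51F30, 53C23. Secondary 20F65}
\keywords{Rough CAT(0) space, asymptotically CAT(0) space, bouquet boundary,
trivial shape, Novikov conjecture}
\maketitle

\section{Introduction}

Buckley and Falk \cite{BF2} showed that the Gromov boundary of a hyperbolic
length space and the ideal boundary of a complete CAT(0) space are instances
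of one construction. They work with the \emph{rough CAT(0)}, or rCAT(0),
spaces of \cite{BF1}: length spaces in which the CAT(0) inequality holds up
to an additive constant. To such a space $X$ they attach a \emph{bouquet
bordification} $\bcl X=X\cup\bbd X$. They prove that it is Hausdorff and
first countable, and that it is compact if $X$ is proper.

It is natural to allow every error that disappears under rescaling.
Following Kar \cite{Ka}, who considered geodesic spaces, we call a metric
space \emph{asymptotically CAT(0)}, or aCAT(0), if all its asymptotic cones
are CAT(0). This class contains the rCAT(0) spaces, and also the length
spaces that are bolic in the sense of \cite{KS}.

Several boundary theories have appeared since \cite{BF2}. Fukaya and Oguni
\cite{FO} treat coarsely convex spaces, and ask how these relate to Kar's
class. Engel and Wulff \cite{EW} treat spaces with suitable combings.
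Closest to this paper is the work of Durham, Minsky, and Sisto \cite{DMS}.
They use rough geodesic rays to compactify discrete, roughly geodesic spaces
that satisfy a sublinear CAT(0) inequality, and they obtain
$\mathcal Z$-structures when the Assouad--Nagata dimension is finite. Their
spaces are also called asymptotically CAT(0). However, a theory of rays
needs the error at a point of a triangle to be small compared with its
distance from the vertices, whereas the condition on cones makes it small
only compared with the diameter. The difference matters.
Example~\ref{X:rays} is a plane, all of whose asymptotic cones are
Euclidean, in which requiring geodesic rays to converge collapses the
boundary to a point.

We therefore use no paths, and build a bordification $\acl X=X\cup\abd X$
from Lipschitz maps of a function space containing $X$. The construction
involves a basepoint $o$ and an exponent $\sigma\in(0,1)$, which is
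arbitrary but fixed throughout. Our first two results extend the main
theorems of \cite{BF2} to all aCAT(0) spaces, and strengthen their
conclusions.

\begin{thm}\label{T:main}
Let $X$ be an aCAT(0) metric space. Then $\acl X$ is metrizable, $X$ is an
open dense subspace, and $\abd X$ is completely metrizable. Moreover:
\begin{enumerate}
\item[(a)] If $x^i,y^i\in X$, $x^i\to\xi\in\abd X$, and
$d(x^i,y^i)=O(d(o,x^i)^\sigma)$, then $y^i\to\xi$.
\item[(b)] Every rough isometry $\psi:X\to X'$ induces a homeomorphism
$\partial\psi:\abd X\to\abd{X'}$ such that
$\psi(x^i)\to\partial\psi(\xi)$ whenever $x^i\to\xi\in\abd X$. This holds
for all choices of basepoints, so $\acl X$ is independent of $o$.
\item[(c)] If $X$ is proper, then $\acl X$ and $\abd X$ are compact. If $X$
is also unbounded, then $\abd X$ is nonempty.
\end{enumerate}
\end{thm}

\begin{thm}\label{T:bouquet}
If $X$ is rCAT(0), then the identity of $X$ extends to a homeomorphism
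$\bcl X\to\acl X$.
\end{thm}

By \cite[Theorems 1.1 and 1.2]{BF2}, we thus recover the ideal and Gromov
bordifications. It also follows that $\bcl X$ is always metrizable, and that
$\bbd X$ is a rough isometry invariant.

Section~\ref{S:prelims} recalls what we need from \cite{BF2}, and
Section~\ref{S:acat} turns the aCAT(0) condition into inequalities.
Section~\ref{S:lip} constructs the Lipschitz maps, and Section~\ref{S:top}
uses them to prove the two theorems above. In Section~\ref{S:shape} we show
that $\abd X$ records the topology of $X$ at infinity, in the following
sense.

\begin{thm}\label{T:shape}
Let $X$ be a proper aCAT(0) space, and let $P$ be the Rips complex, with
sufficiently large parameter, of a net in $X$. Then $P$ is contractible, and
$\bP=P\cup\abd X$ is a metrizable compactification of $P$ of trivial shape,
with $\dim\bP=\dim P$.
\end{thm}

\begin{cor}\label{C:groups}
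Let $G$ act properly and cocompactly by isometries on a proper aCAT(0) space
$X$. Then $\abd X$ is finite dimensional, and its reduced \v Cech cohomology
in degree $k$ is $H^{k+1}(G;\Z G)$. If $G$ is torsion-free, then the
assembly maps for the algebraic $K$- and $L$-theory of $\Z G$ are split
injective, and $G$ satisfies the Novikov conjecture.
\end{cor}

No assumption on large-scale dimension is made here. The range $\sigma<1$ is
optimal: by Example~\ref{X:torus}, no boundary theory can satisfy both
Theorem~\ref{T:shape} and the version of Theorem~\ref{T:main}(a) with
$d(x^i,y^i)=o(d(o,x^i))$. We do not prove that $\abd X$ is a
$\mathcal Z$-set in $\bP$, as is done in \cite{DMS} and \cite{EW} under
their hypotheses. Nor do we claim that $\acl X$ is independent of $\sigma$
when $X$ is not rCAT(0).

\section{Preliminaries}\label{S:prelims}

We write $|x|=d(o,x)$, and use $\wedge$ and $\vee$ for minimum and maximum.
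A \emph{rough isometry} is a map that changes distances by at most an
additive constant, and whose image is within bounded distance of every point
of the target. An \emph{asymptotic cone} of $X$ is an ultralimit of pointed
spaces $(X,d/R_n,x_n)$, where $R_n\to\infty$ and the points $x_n$ are
arbitrary. See \cite{BH} for ultralimits and CAT(0) spaces. A compact
metrizable space has \emph{trivial shape} if every continuous map from it to
a finite polyhedron is null-homotopic. Such a space is \v Cech acyclic.

For the rest of this section, $X$ is $C$-rCAT(0). Thus $X$ is a length
space, and the CAT(0) inequality holds up to the constant $C$ for every
triangle with vertices $x,y,z$ whose sides exceed the distances between
their endpoints by at most $1/(1\vee\diam\{x,y,z\})$; see
\cite[Section 3]{BF2}.

Call a path from $x$ to $y$ \emph{short} if its length is at most
$d(x,y)+1/(1\vee d(x,y))$. Subpaths of short paths are short, and constant
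speed short paths $\omega,\omega':[0,1]\to X$ with $\omega(0)=\omega'(0)$
satisfy
\begin{equation}\label{E:convex}
d(\omega(t),\omega'(t))\le t\,d(\omega(1),\omega'(1))+C;
\end{equation}
see \cite[Lemmas 4.4 and 3.6]{BF2}. A \emph{bouquet} is a sequence of unit
speed short paths $\omega_n$ from $o$, with lengths increasing to infinity,
such that $d(\omega_m(t),\omega_n(t))$ is uniformly bounded where defined.
The set $\bbd X$ consists of bouquets, where $(\omega_n)$ and $(\omega_n')$
are identified if $d(\omega_m(t),\omega_n'(t))$ is uniformly bounded.

As in \cite[Section 6]{BF2}, represent each point of $\bbd X$ by a standard
bouquet, for which the uniform bound is $2C+2$, and each $x\in X$ by a
sufficiently short unit speed path from $o$ to $x$. Put $|\zeta|=\infty$ for
boundary points. For $\zeta\in\bcl X$ and finite $t\le|\zeta|$, let
$\zeta(t)$ be the point at time $t$ on one of the representing paths. By
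\eqref{E:convex}, there is $C_0$ with
\begin{equation}\label{E:B1}
d(\zeta(t),\eta(t))\le\frac t{t'}\,d(\zeta(t'),\eta(t'))+C_0,
\qquad t\le t'\le|\zeta|\wedge|\eta|.
\end{equation}
We take the bouquet topology to be given by the neighborhood bases of
\cite[Theorem 6.9]{BF2}. It is first countable, and $X$ with its metric
topology is an open subspace. By \cite[Lemma 6.3 and (6.8)]{BF2}, for
$\xi\in\bbd X$ we have
\begin{equation}\label{E:B2}
\zeta^i\to\xi\iff|\zeta^i|\to\infty\ \text{ and }\
\sup_t\,\limsup_i\,d(\zeta^i(t),\xi(t))<\infty.
\end{equation}

\section{Asymptotically CAT(0) spaces}\label{S:acat}

For points $x,y,z$ of a metric space and $0\le t\le1$, put
$$
e_t(x,y;z)=\bigl((1-t)d(x,z)^2+t\,d(y,z)^2-t(1-t)d(x,y)^2\bigr)^{1/2}.
$$
This is the distance from $\bar z$ to $(1-t)\bar x+t\bar y$ in a Euclidean
comparison triangle. In particular, $d(x,z)\le e_t(x,y;z)+d(x,y)$. The next
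lemma is a version of \cite[Theorem 8]{Ka} that does not require geodesics.

\begin{lem}\label{L:delta}
A metric space $X$ is aCAT(0) if and only if there are a concave function
$\d:[0,\infty)\to[1,\infty)$ with $\d(R)=o(R)$, and points $m_t(x,y)\in X$
for $x,y\in X$ and $0\le t\le1$, such that
\begin{equation}\label{E:CN}
d(z,m_t(x,y))\le e_t(x,y;z)+\d(\diam\{x,y,z\}),\qquad z\in X.
\end{equation}
If $X$ is rCAT(0), then $\d$ can be taken to be constant.
\end{lem}

\begin{proof}
Inequality \eqref{E:CN} passes to every asymptotic cone with no error term.
For $t=1/2$ this is the Bruhat--Tits inequality, which characterizes CAT(0)
spaces among complete metric spaces \cite[II.1.9]{BH}.

Conversely, let $X$ be aCAT(0). Choose $m=m_t(x,y)$ to minimize
$e_t(x,y;\cdot)$ up to an error of $1$. Then $d(x,m)\le2d(x,y)+1$. Let
$\d_0(R)$ be the supremum of $0\vee(d(z,m)-e_t(x,y;z))$ over all $t$ and all
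triples of diameter at most $R$, so that $\d_0(R)\le3R+1$. If $\d_0(R)$ is
not $o(R)$, then some asymptotic cone contains points $x,y,z,m$ such that
$m$ minimizes $e_t(x,y;\cdot)$ and $d(z,m)>e_t(x,y;z)$. But in a CAT(0)
space, the point $m'$ at parameter $t$ on $[x,y]$ satisfies $e_t(x,y;m')=0$
and $d(\cdot,m')\le e_t(x,y;\cdot)$. Hence $m=m'$, a contradiction. We may
now take $\d$ to be the least concave majorant of $1+\d_0$.

Finally, let $X$ be $C$-rCAT(0). Put $m_t(x,y)=\omega(t)$ for a constant
speed short path $\omega$ from $x$ to $y$. Given $z$, a sufficiently short
path $\omega'$ from $x$ to $y$ satisfies $d(z,\omega'(t))\le e_t(x,y;z)+C$.
By \eqref{E:convex}, we get \eqref{E:CN} with $\d=1\vee2C$.
\end{proof}

From now on $X$ is aCAT(0), and we fix $\d$ and $m_t$. We write
$$ t\cdot x=m_t(o,x),\qquad \ka(R)=\sqrt{(1+R)\d(R)}. $$
Both $\d$ and $\ka$ are positive and concave. Hence they are nondecreasing
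and subadditive, and $\ka(aR)\le a\ka(R)$ for $a\ge1$. Also $\d=O(\ka)$ and
$\sqrt{1+R}\le\ka(R)=o(R)$. Constants implicit in $O(\cdot)$ may depend on
$\d$, $\sigma$, and other fixed parameters, but never on points or on the
radius $\rho$ introduced below.

\begin{lem}\label{L:basic}
Let $x,y,u\in X$ and $t,t'\in[0,1]$.
\begin{enumerate}
\item[(a)] $\bigl||t\cdot x|-t|x|\bigr|\le\d(|x|)$ and
$d(x,t\cdot x)\le(1-t)|x|+\d(|x|)$.
\item[(b)] If $|u|\le t|x|+\eta$ and $d(x,u)\le(1-t)|x|+\eta$, where
$\eta=O(\d(|x|))$, then $e_t(o,x;u)$ and $d(u,t\cdot x)$ are $O(\ka(|x|))$.
\item[(c)] If $0,\bar x,\bar y\in\R^2$ form a comparison triangle for
$o,x,y$, then
$$ d(t\cdot x,t'\cdot y)\le|t\bar x-t'\bar y|+O(\ka(|x|+|y|)). $$
\end{enumerate}
\end{lem}

\begin{proof}
For (a), take $z=o$ and $z=x$ in \eqref{E:CN} and use the triangle
inequality. In (b), expansion gives $e_t(o,x;u)^2\le\eta|x|+\eta^2$, and we
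then apply \eqref{E:CN}. For (c), put $R=|x|+|y|$ and $u=t\cdot x$. By
\eqref{E:CN}, $|u|\le|t\bar x|+\d(R)$ and $d(y,u)\le|\bar y-t\bar x|+\d(R)$.
Hence $e_{t'}(o,y;u)^2\le|t\bar x-t'\bar y|^2+O(\ka(R)^2)$, and we apply
\eqref{E:CN} once more.
\end{proof}

The following example explains why we do not use rays or bouquets.

\begin{exa}\label{X:rays}
Let $h(r)=1/\log(e+r)$. Give the complex plane, with $r=|z|$, the length
element $|dr|\vee\bigl(|dz|/\sqrt{1+h(r)^2}\bigr)$. Its ratio to $|dz|$
tends to $1$ at infinity, so we get a proper geodesic space whose asymptotic
cones are all $\R^2$. Every path $r\mapsto re^{i\vartheta(r)}$ with
$r|\vartheta'(r)|\le h(r)$ has length element $dr$, and so is a geodesic
ray. Since $\int_1^\infty h(r)\,dr/r=\infty$, any two sequences tending to
infinity have subsequences lying on one such ray. Thus a metrizable
compactification in which all geodesic rays converge has only one boundary
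point.
\end{exa}

\section{Lipschitz constructions}\label{S:lip}

Let $E$ be the space of functions $X\to\R$ that differ from $d(o,\cdot)$ by
a bounded function, with the distance $\|f-g\|=\sup|f-g|$. It is a translate
of $\ell^\infty(X)$, so it is complete and convex. We embed $X$
isometrically in $E$ by identifying $x$ with $d(x,\cdot)$, and write
$$ |f|=\|f-o\|,\qquad r(f)=\dist(f,X). $$

The plan is as follows. The map $x\mapsto\la^{-1}\cdot x$ contracts only up
to an additive error, but an infimal convolution, as in McShane's extension
formula \cite{Mc}, turns it into a true contraction of $E$. Iterating this
contraction might carry us away from $X$, relative to the current scale. So
we alternate it with a map $Q$ that pulls functions back towards $X$. The
Lipschitz constant of $Q$ is universal, and hence negligible compared with
$\la$ when $\la$ is large. All these maps are defined by formulas in $d$;
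the chosen points $m_t(x,y)$ appear only in estimates.

\subsection{Moving towards $X$}

For $f\in E$ and $u,z\in X$, define
\begin{gather*}
G_f(u)=\sup_{x\in X}\bigl(d(u,x)-2f(x)\bigr),\qquad H_f=G_f-\inf G_f,\\
Qf(z)=\inf_{u\in X}\bigl(d(z,u)+2^{19}H_f(u)\bigr).
\end{gather*}
Thus $Qf$ is a regularized weighted circumcenter. The use of uniform
convexity to build retractions goes back to Lindenstrauss \cite{Li}.

\begin{lem}\label{L:Q}
The map $Q:E\to E$ fixes $X$ pointwise and is $K$-Lipschitz, where $K=8^7$.
There is $r_0\ge1$ such that $r(Qf)\le(r(f)\vee r_0)/8$ for all $f\in E$.
\end{lem}

\begin{proof}
For $p\in X$ we have $G_p=H_p=d(p,\cdot)$, and so $Qp=p$. Also
$\|G_f-G_g\|\le2\|f-g\|$, which gives the Lipschitz constant
$4\cdot2^{19}=K$.

Choose $r_0\ge1$ so that $\d(16r)\le2^{-15}r$ for $r\ge r_0$. Fix
$r>r(f)\vee r_0$ and $p\in X$ with $\|f-p\|\le r$. Put $a=2^{-15}r$ and
$\mu=\inf G_f$. Since $|G_f-d(p,\cdot)|\le2r$, we have $|\mu|\le2r$ and
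\begin{equation}\label{E:coercive}
d(u,p)\le H_f(u)+4r,\qquad u\in X.
\end{equation}

We claim that $d(u,v)\le r/8$ whenever $H_f(u),H_f(v)\le a$. Both points lie
within $5r$ of $p$, so $m=m_{1/2}(u,v)$ lies within $6r$ of $p$ by
\eqref{E:CN}. Since $G_f(m)\ge\mu$, there is $x$ with
$$ d(m,x)-2f(x)\ge\mu-a. $$
The left side is at most $8r-d(p,x)$ and the right side is at least $-3r$.
Thus $d(p,x)\le11r$, and $M:=d(u,x)\vee d(v,x)\le16r$. By \eqref{E:CN},
$$ M\le\mu+a+2f(x)\le d(m,x)+2a\le\sqrt{M^2-d(u,v)^2/4}+3a. $$
Hence $d(u,v)^2\le24aM\le r^2/64$, as claimed.

Now choose $v$ with $2^{19}H_f(v)\le r/8$. Then $H_f(v)\le a$ and
$Qf\le d(v,\cdot)+r/8$. If $H_f(u)>a$, then \eqref{E:coercive} gives
$d(u,v)\le H_f(u)+9r\le2^{19}H_f(u)$. Together with the claim, this shows
that $d(u,v)\le2^{19}H_f(u)+r/8$ for all $u$, so $Qf\ge d(v,\cdot)-r/8$.
Thus $r(Qf)\le r/8$.
\end{proof}

The lemma gives $r(Q^if)\le8^{-i}r(f)\vee r_0$ and
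$\|Qf-f\|\le(K+1)r(f)$. Summing, we obtain
\begin{equation}\label{E:tail}
\|Q^nf-Q^jf\|=O(8^{-j}r(f)+n),\qquad0\le j\le n.
\end{equation}

\subsection{Radial maps}

Let $0<\ell\le1$, and let $\phi:[0,\infty)\to[0,\infty)$ be $\ell$-Lipschitz
with $\phi(0)=0$. Put $\tau(R)=\phi(R)/R$ and $\tau(0)=\ell$. Write
$\pi x=\tau(|x|)\cdot x$ and $e(x,u)=e_{\tau(|x|)}(o,x;u)$, and define
$$ S_\phi f(z)=\inf_{x,u\in X}\bigl(d(z,u)+2e(x,u)+2\ell f(x)\bigr). $$

\begin{lem}\label{L:S}
The map $S_\phi:E\to E$ is $2\ell$-Lipschitz, and
$\|S_\phi p-\pi p\|=O(\ka(|p|))$ for $p\in X$. The infimum may be restricted
to pairs with $|x|+|u|=O(1+|f|)$. The implicit constants depend on $\phi$
only through $\ell$.
\end{lem}

\begin{proof}
By the cosine rule, $v\mapsto\tau(|v|)v$ is $\ell$-Lipschitz on $\R^2$.
Write $e=e(x,u)$. By \eqref{E:CN} and Lemma~\ref{L:basic}(c),
$$ d(u,\pi p)\le e+\ell d(x,p)+O(\ka(|u|+|x|+|p|)). $$
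Now $|u|\le e+|x|$ and $|x|\le|p|+d(x,p)$. Since $\ka$ is subadditive and
sublinear, the error term is at most $e/2+\ell d(x,p)/2+O(\ka(|p|))$. Hence
the expression in the infimum is at least
$$ d(z,\pi p)+e/2+\ell d(x,p)/2-2\ell\|f-p\|-O(\ka(|p|)). $$
For $(x,u)=(p,\pi p)$, it is at most
$d(z,\pi p)+2\ell\|f-p\|+O(\ka(|p|))$, by Lemma~\ref{L:basic}(a),(b). Taking
$f=p$ in these two bounds gives the estimate for $S_\phi p$. Taking $p=o$
shows that only pairs with $e+|x|=O(1+|f|)$ matter. The Lipschitz bound is
clear from the formula.
\end{proof}

We now fix the remaining parameters. Put $\e=(1-\sigma)/64$ and
$$ s=1-32\e,\qquad\b=1-3\e,\qquad\g=1-2\e,\qquad\a=1-\e, $$
so that $\sigma\vee\frac12<s<\b<\g<\a<1$. Define $\la$ by $(2\la)^\e=4K$,
and let $T=S_\phi\circ Q$, where $\phi(R)=R/\la$ and $\ell=1/\la$. Then $T$
is Lipschitz with constant
$$ \theta=2K/\la=(2\la)^{-\a}<1/4, $$
and
\begin{equation}\label{E:T}
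\|Tf-\la^{-1}\cdot p\|\le\theta\|f-p\|+O(\ka(|p|)),\qquad f\in E,\ p\in X.
\end{equation}
In particular $|Tf|\le\theta|f|+O(1)$.

\begin{lem}\label{L:N}
There is $B\ge r_0$ such that $N=\{f\in E\mid r(f)\le B\ka(|f|)\}$ has the
following property. If $f\in N$ and $|f|$ is large enough, then $Tf\in N$
and $|f|/(2\la)\le|Tf|\le2|f|/\la$.
\end{lem}

\begin{proof}
For any $f\in E$, choose $v\in X$ with $\|Qf-v\|\le r(f)/8+r_0$. Then
$|v|=O(1+|f|)$, so Lemma~\ref{L:S} gives
$$ r(Tf)\le r(f)/(4\la)+C_1\ka(|f|) $$
for some constant $C_1$. Let $B=r_0\vee4\la C_1$. For $f\in N$, \eqref{E:T}
and Lemma~\ref{L:basic}(a) give $|Tf|=|f|/\la+O(\ka(|f|))$, which proves the
bounds on $|Tf|$. It follows that
$r(Tf)\le B\ka(|f|)/(2\la)\le B\ka(|Tf|)$.
\end{proof}

\subsection{Folding maps}

Let $\rho$ be large. From now on $\phi$ and $\pi$ refer to the $1$-Lipschitz
function
$$
\phi(R)=\begin{cases}
R,&R\le4\rho,\\ 8\rho-R,&4\rho\le R\le7\rho,\\ \rho,&R\ge7\rho,
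\end{cases}
$$
and $\Pi=S_\phi$. The fold in $\phi$ will send distant points well inside
the region where our map is the identity.

Let $\chi_1,\chi_2,\chi_3$ be the piecewise affine partition of unity on
$[0,\infty)$ in which $\chi_1$ falls from $1$ to $0$ on $[3\rho,4\rho]$, and
$\chi_3$ rises from $0$ to $1$ on $[14\la\rho,15\la\rho]$. Define $F:E\to E$
recursively by
$$ Ff=\chi_1(|f|)\,f+\chi_2(|f|)\,\Pi f+\chi_3(|f|)\,F(Tf). $$
The recursion terminates because $|Tf|\le|f|/2$ when $|f|\ge\rho$.

\begin{lem}\label{L:F}
For large $\rho$, the following hold.
\begin{enumerate}
\item[(a)] $F$ is $O(1)$-Lipschitz on $E$. For $R\ge15\la\rho$, it is
$O((\rho/R)^\a)$-Lipschitz on $\{f\in N\mid|f|\ge R\}$.
\item[(b)] $\|Fp-\pi p\|=O(\ka(\rho))$ for $p\in X$ with $|p|\le17\la\rho$.
\item[(c)] $r(Ff)=O(\ka(\rho))$ and $|Ff|=\phi(|f|)+O(\ka(\rho))$ for
$f\in N$.
\end{enumerate}
\end{lem}

\begin{proof}
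(a) Each $Ff$ is a convex combination of elements $g$ and $\Pi g$ with
$|g|\le15\la\rho$, so $|Ff|=O(\rho)$. The weights are
$O(1/\rho)$-Lipschitz. Therefore
$$
\|Ff-Fg\|\le O(\|f-g\|)+
\bigl(\chi_3(|f|)\wedge\chi_3(|g|)\bigr)\|FTf-FTg\|.
$$
Iterating and summing a geometric series gives the first statement. For the
second, let $k$ be the largest integer with $(2\la)^{-k}R\ge15\la\rho$. By
Lemma~\ref{L:N}, $F=F\circ T^k$ on the given set, and
$\theta^k=O((\rho/R)^\a)$.

(b) We check that each term of positive weight is within $O(\ka(\rho))$ of
$\pi p$. For $\Pi p$ this is Lemma~\ref{L:S}. If $\chi_1(|p|)>0$, then
$\pi p=1\cdot p$ is within $\d(|p|)$ of $p$. Suppose $\chi_3(|p|)>0$, and
put $p'=\la^{-1}\cdot p$. Then $7\rho\le|p'|\le18\rho$, so $Fp'=\Pi p'$. By
(a) and \eqref{E:T}, $F(Tp)$ is within $O(\ka(\rho))$ of $\pi p'$.
Lemma~\ref{L:basic}(a) gives
$$ |\pi p'|\le\rho+\d(|p|),\qquad d(p,\pi p')\le|p|-\rho+3\d(|p|), $$
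so $d(\pi p',\pi p)=O(\ka(\rho))$ by Lemma~\ref{L:basic}(b).

(c) If $|f|\le16\la\rho$, choose $p\in X$ within $O(\ka(\rho))$ of $f$, and
use (a), (b), and Lemma~\ref{L:basic}(a). Otherwise replace $f$ by its first
iterate $T^kf$ with $|T^kf|\le16\la\rho$. By Lemma~\ref{L:N}, $T^kf\in N$
and $|T^kf|\ge8\rho$, so neither $Ff$ nor $\phi(|f|)$ changes.
\end{proof}

\begin{dfn}
The \emph{folding map} of radius $\rho$ is $q=Q^n\circ F$, where
$n=\lceil\log_8\rho\rceil$. We write $Y=\{f\in E\mid r(f)\le r_0\}$, a
closed subset of $E$ with $X\subset Y\subset N$.
\end{dfn}

\begin{prop}\label{P:q}
For large $\rho$, the map $q$ is Lipschitz, $q(Y)\subset Y$, and:
\begin{enumerate}
\item[(a)] $qx=x$ for $x\in X$ with $|x|\le3\rho$;
\item[(b)] $\|qf-Ff\|=O(\ka(\rho))$ and $|qf|=\phi(|f|)+O(\ka(\rho))$ for
$f\in Y$;
\item[(c)] $q$ is $O(\rho^8R^{-\a})$-Lipschitz on $\{f\in Y\mid|f|\ge R\}$
for $R\ge15\la\rho$.
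\end{enumerate}
\end{prop}

\begin{proof}
For $f\in Y$ we have $r(Ff)\le\rho$, so $r(qf)\le r_0$. Part (a) is clear.
Part (b) follows from Lemma~\ref{L:F}(c) and \eqref{E:tail} with $j=0$. Part
(c) follows from Lemma~\ref{L:F}(a), since $K^n=O(\rho^7)$.
\end{proof}

\subsection{Stability}

The Lipschitz constant $\rho^7$ of $Q^n$ is too large for points at distance
about $\rho$ from $o$. There we use a H\"older-type estimate instead, and we
allow the metric to be perturbed at the same time. Put
$$ w(R)=\rho^s(R/\rho)^\a, $$
and note that $R^s\le w(R)\le\rho^{s-1}R$ for $R\ge\rho$.

\begin{lem}\label{L:shadow}
Fix $M>0$, and let $\rho$ be large in terms of $M$. Let $f\in N$ with
$|f|\ge\rho$, put $f_i=T^if$, and let $k$ be the first index with
$|f_k|\le16\la\rho$. Suppose $g_0,\dots,g_k\in E$ satisfy
$$ \|f-g_0\|\le w(|f|),\qquad\|g_{i+1}-Tg_i\|\le M\sqrt{1+|g_i|}. $$
Then $\|f_i-g_i\|\le2w(|f_i|)$ for $i\le k$. In particular
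$\|f_k-g_k\|=O(\rho^s)$.
\end{lem}

\begin{proof}
Put $w_i=w(|f_i|)$ and $u_i=\|f_i-g_i\|/w_i$, so $u_0\le1$. By
Lemma~\ref{L:N}, $|f_i|\ge\rho$ for $i\le k$, and $w_{i+1}\ge\theta w_i$ for
$i<k$. As long as $u_i\le2$, we have $|g_i|\le2|f_i|$, and so
$$
u_{i+1}\le u_i+O\bigl(\sqrt{|f_i|}/w_i\bigr)
=u_i+O\bigl(\rho^{1/2-s}(\rho/|f_i|)^{\a-1/2}\bigr).
$$
Since $|f_{i+1}|\le|f_i|/2$, the sum of these increments is
$O(\rho^{1/2-s})$. This is less than $1$ for large $\rho$, and the lemma
follows by induction.
\end{proof}

Everything so far applies equally to pseudometrics. Let $d$ and $d'$ be
aCAT(0) pseudometrics on the same set, with the same basepoint and with
$|d-d'|\le c$. They define the same space $E$. We mark objects built from
$d'$ with a prime, and allow constants to depend on $c$ and $\d'$.

\begin{lem}\label{L:prime}
For $f\in E$, we have $\|Qf-Q'f\|=O(1)$ and
$\|Tf-T'f\|=O(\sqrt{1+|f|})$. If $|f|\le16\la\rho$, then
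$\|Ff-F'f\|=O(\sqrt\rho)$.
\end{lem}

\begin{proof}
The first estimate holds because $|G_f-G_f'|\le c$. Consider either of our
two radial maps, and put $R=1+|f|$. By Lemma~\ref{L:S}, we may restrict the
infima for $d$ and $d'$ to a common set of pairs with $|x|+|u|=O(R)$. On
this set, $e(x,u)^2$ and $e'(x,u)^2$ differ by
$O(R+R^2\operatorname{Lip}\tau)$. So the two infima differ by
$O(\sqrt R+R\sqrt{\operatorname{Lip}\tau})$. For the radial map in $T$, the
function $\tau$ is constant, and the second estimate follows. For $\Pi$ we
have $\operatorname{Lip}\tau=O(1/\rho)$, so $\|\Pi f-\Pi'f\|=O(\sqrt\rho)$
when $|f|=O(\rho)$.

If $|f|\le16\la\rho$, the recursions for $F$ and $F'$ stop after one step.
Thus $Ff$ is a convex combination of $f$, $\Pi f$, $Tf$, and $\Pi Tf$, all
within $O(\rho)$ of $o$. Passing to $d'$ changes these four elements by
$O(\sqrt\rho)$ and their weights by $O(1/\sqrt\rho)$.
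\end{proof}

\begin{prop}\label{P:stable}
Let $\rho$ be large. If $f\in Y$, $f'\in Y'$, $|f|\ge\rho$, and
$\|f-f'\|\le w(|f|)$, then $\|qf-q'f'\|\le\rho^\b$.
\end{prop}

\begin{proof}
By Lemma~\ref{L:prime}, we may apply Lemma~\ref{L:shadow} with
$g_i=(T')^if'$. For $i<k$ we get
$|g_i|'\ge(1-2\rho^{s-1})|f_i|-c\ge15\la\rho$. Hence $F'f'=F'g_k$, and also
$Ff=Ff_k$. By Lemmas \ref{L:prime} and \ref{L:F}(a),
$$ \|Ff-F'f'\|\le\|Ff_k-F'f_k\|+O(\|f_k-g_k\|)=O(\rho^s). $$
Let $j=\lceil4\e\log_8\rho\rceil\le n$. We use the Lipschitz bound and
Lemma~\ref{L:prime} for the first $j$ applications of $Q$ and $Q'$, and
\eqref{E:tail} for the rest. Since $r(Ff)$ and $r'(F'f')$ are at most
$\rho$, and $K^j=O(\rho^{28\e})$, this gives
$$ \|qf-q'f'\|=O(K^j\rho^s+8^{-j}\rho+n)=O(\rho^{1-4\e}). $$
The right side is at most $\rho^\b$ for large $\rho$.
\end{proof}

\section{The boundary and its topology}\label{S:top}

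Let $\rho_0=1$ and $\rho_{m+1}=2^{\rho_m}$. Let $q_m$ be the folding map of
radius $\rho_m$, and put $A_m=\{f\in Y\mid|f|\ge\rho_m/2\}$. We use only
indices $m\ge m_0$, where $m_0$ is large. By Proposition~\ref{P:q}(b), for
$f\in Y$ we then have
\begin{equation}\label{E:norms}
|q_mf|\ge3\rho_m/4\ \text{ if }|f|\ge\rho_m,\qquad
|q_mf|\le2\rho_m\ \text{ if }f\in A_{m+1}.
\end{equation}
In particular $q_m(A_{m+1})\subset A_m$. By Proposition~\ref{P:q}(c) and the
growth of $(\rho_m)$, the map $q_m$ is $\rho_{m+1}^{-\g}$-Lipschitz on
$A_{m+1}$. Write $q_{mn}=q_m\circ\dots\circ q_{n-1}$ for $m<n$, and let
$q_{mn}$ be the identity for $m\ge n$. Then
\begin{equation}\label{E:contract}
\|q_{mn}f-q_{mn}g\|\le\rho_n^{-\g}\|f-g\|,\qquad f,g\in A_n,\ m<n.
\end{equation}

\begin{dfn}
A \emph{thread} is a sequence $\zeta=(\zeta_m)_{m\ge m_0}$ in $Y$ with
$\zeta_m=q_m\zeta_{m+1}$ for all $m$. We identify $x\in X$ with the unique
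thread $(x_m)$ that is eventually equal to $x$. The boundary $\abd X$ is the
set of threads with $\zeta_m\in A_m$ for all $m$. We give
$\acl X=X\cup\abd X$ the topology induced by the product $\prod_mY$.
\end{dfn}

Put $|\zeta|=\infty$ for $\zeta\in\abd X$. By Proposition~\ref{P:q}(a) and
\eqref{E:norms}, every $\zeta\in\acl X$ satisfies
\begin{equation}\label{E:levels}
\zeta_m=\zeta\ \text{ if }|\zeta|\le3\rho_m,\qquad
|\zeta_m|\ge3\rho_m/4\ \text{ if }|\zeta|\ge\rho_m.
\end{equation}
We say that sequences $(\zeta^i)$ and $(\eta^i)$ in $\acl X$ \emph{merge} if
$|\zeta^i|,|\eta^i|\to\infty$ and $\|\zeta^i_m-\eta^i_m\|\to0$ for every
$m$. Since each $A_m$ is complete, a sequence converges to a boundary point
if any two of its subsequences merge.

\begin{lem}\label{L:merge}
\textup{(a)} Suppose $|\zeta^i|,|\eta^i|\to\infty$ and
$\limsup_i\|\zeta^i_n-\eta^i_n\|=O(\rho_n^\b)$ as $n\to\infty$. Then
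$(\zeta^i)$ and $(\eta^i)$ merge.

\textup{(b)} Suppose $X$ is proper, $n_i\to\infty$, and $f^i\in A_{n_i}$.
Then there is $\xi\in\abd X$ such that, along a subsequence,
$q_{mn_i}f^i\to\xi_m$ for every $m$.
\end{lem}

\begin{proof}
In (a), \eqref{E:contract} and \eqref{E:levels} give
$\limsup_i\|\zeta^i_m-\eta^i_m\|=O(\rho_n^{\b-\g})$ for all large $n$, and
$\b<\g$. In (b), for fixed $n$ and large $i$, the points $q_{nn_i}f^i$ lie
in $A_n$ and within $r_0+1$ of a fixed compact subset of $X$. Pass to a
diagonal subsequence along which, for each $n$, they are eventually within
$2r_0+3$ of each other. By \eqref{E:contract}, each sequence
$(q_{mn_i}f^i)_i$ is then Cauchy, and the limits form a point of $\abd X$.
\end{proof}

\begin{prop}\label{P:threads}
Let $d,d'$ be as in Proposition~\ref{P:stable}, and let $(y'_m)$ denote the
thread of $y$ for $d'$. For every $M$ there is $m_1$ such that
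$$
\|x_m-y'_m\|\le\rho_m^\b\qquad\text{whenever $m\ge m_1$ and }
d(x,y)\le M(1+|x|)^\sigma.
$$
\end{prop}

\begin{proof}
We use downward induction on $m$, taking $m_1$ large independently of $x$
and $y$. If $|x|<\rho_m$, then $x_m=d(x,\cdot)$ and $y'_m=d'(y,\cdot)$.
Their distance is at most $M(1+|x|)^\sigma+c\le\rho_m^\b$.

If $|x|\ge\rho_m$, we apply Proposition~\ref{P:stable} with $\rho=\rho_m$,
$f=x_{m+1}$, and $f'=y'_{m+1}$. It remains to check its hypothesis. If
$|x|<\rho_{m+1}$, then
$$ \|f-f'\|\le M(1+|x|)^\sigma+c\le|x|^s\le w(|f|). $$
Otherwise $f\in A_{m+1}$, and the inductive hypothesis gives
$$
\|f-f'\|\le\rho_{m+1}^\b\le\rho_m^{s-\a}(\rho_{m+1}/2)^\a\le w(|f|).
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The space $\prod_mY$ is completely metrizable, and $\abd X$ is closed in it.
The inclusion $X\to\acl X$ is continuous, since on a bounded set each
coordinate is a finite composition of Lipschitz maps. By \eqref{E:levels},
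the open set $\{\zeta\in\acl X\mid|\zeta_m|<\rho_m/2\}$ is the ball
$B(o,\rho_m/2)$ of $X$, and on it $\zeta\mapsto\zeta_m$ inverts the
inclusion. So $X$ is an open subspace. It also follows from \eqref{E:levels}
that $|\zeta^i|\to\infty$ whenever $(\zeta^i)$ converges to a boundary
point.

Given $\xi\in\abd X$, choose $x^n\in X$ within $r_0+1$ of $\xi_n$. By
\eqref{E:norms}, $\rho_n/2\le|x^n|\le3\rho_n$ for large $n$. Thus
$x^n_n=x^n\in A_n$, and $x^n\to\xi$ by \eqref{E:contract}. So $X$ is dense.
This also shows that the choices of $\d$, $r_0$, and $m_0$ are immaterial:
$\abd X$ is the set of coordinatewise limits in $E$ of sequences in $X$
tending to infinity, and each coordinate is a continuous function of the
next.

Part (a) follows from Proposition~\ref{P:threads}, with $d'=d$, and
Lemma~\ref{L:merge}(a).

For (b), note that $X'$ has the same asymptotic cones as $X$. Let $W$ be the
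set of pairs $(x,x')\in X\times X'$ with $x'$ within $c_1$ of $\psi(x)$.
Take $c_1$ so large that $W$ contains the pair of basepoints and projects
onto both factors. The two metrics pull back to pseudometrics on $W$ with
bounded difference, and our formulas commute with these pullbacks. By
Proposition~\ref{P:threads}, $\|x_n-x'_n\|\le\rho_n^\b$ as functions on $W$,
for all large $n$ and all $(x,x')\in W$. By Lemma~\ref{L:merge}(a), two
sequences in $W$ therefore merge in $\acl X$ if and only if they merge in
$\acl{X'}$. This gives a bijection $\partial\psi$ with the stated property.
If $\xi^i\to\xi$ in $\abd X$, choose $x^i\in X$ within $1/i$ of $\xi^i$,
with $\psi(x^i)$ within $1/i$ of $\partial\psi(\xi^i)$, for fixed metrics on
the bordifications. Then $x^i\to\xi$, so
$\partial\psi(\xi^i)\to\partial\psi(\xi)$. By symmetry, the inverse is also
continuous.

For (c), a sequence in $\acl X$ has either a subsequence in a compact subset
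of $X$, or a subsequence with $|\zeta^i|\ge\rho_{n_i}$ and $n_i\to\infty$.
In the second case, apply Lemma~\ref{L:merge}(b) with $f^i=\zeta^i_{n_i}$.
Thus $\acl X$ is compact, and the other statements follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:bouquet}]
By Lemma~\ref{L:delta}, we may assume that $\ka(R)=O(\sqrt{1+R})$. Let
$\omega$ be a unit speed short path from $o$ to $x$. If $p$ lies on $\omega$
and $0\le t\le1$, then Lemma~\ref{L:basic}(b), applied to the point at
fraction $t$ of the subpath from $o$ to $p$, gives
\begin{equation}\label{E:path}
\dist(t\cdot p,\omega)=O(\sqrt{1+|p|}).
\end{equation}

Suppose $f\in Y$, $|f|\ge\rho$, and $\|f-g_0\|\le w(|f|)$ for some $g_0$ on
$\omega$. By \eqref{E:path} and \eqref{E:T}, we can choose $g_1,g_2,\dots$
on $\omega$ satisfying the hypothesis of Lemma~\ref{L:shadow}, with $M$
independent of $\omega$. By that lemma and Lemma~\ref{L:F}(a),(b), $Ff=Ff_k$
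lies within $O(\rho^s)$ of $\pi g_k$. Hence $\dist(qf,\omega)=O(\rho^s)$, by
\eqref{E:path} and Proposition~\ref{P:q}(b).

Downward induction, as in Proposition~\ref{P:threads}, now gives
$\dist(x_m,\omega)=O(\rho_m^s)$ whenever $m$ is large and $|x|\ge\rho_m$. If
$|x|\ge\rho_{m+1}$, then also $|x_m|=\rho_m+O(\sqrt{\rho_m})$, and so
$$ \|x_m-\omega(\rho_m)\|=O(\rho_m^s). $$

Let $\xi\in\bbd X$. By this estimate and Lemma~\ref{L:merge}(a), the
endpoints of the paths representing $\xi$ converge to a point
$\iota(\xi)\in\abd X$. Let $\iota$ be the identity on $X$. For large $m$ we
then have
$$
\|\iota(\zeta)_m-\zeta(\rho_m)\|=O(\rho_m^s),\qquad
\zeta\in\bcl X,\ |\zeta|\ge\rho_{m+1}.
$$
Consequently, when $|\zeta^i|,|\eta^i|\to\infty$,
\begin{equation}\label{E:equiv}
\sup_t\,\limsup_i\,d(\zeta^i(t),\eta^i(t))<\infty
\iff(\iota\zeta^i)\text{ and }(\iota\eta^i)\text{ merge}.
\end{equation}
Indeed, the forward implication follows from Lemma~\ref{L:merge}(a). For the
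converse, use \eqref{E:B1} with $t'=\rho_m$ and let $m\to\infty$; this even
bounds the supremum by $C_0$.

Applied to constant sequences, \eqref{E:equiv} shows that $\iota$ is
injective. With \eqref{E:B2} and first countability, it shows that $\iota$
is a homeomorphism onto its image.

Finally, let $\eta\in\abd X$, and choose $x^i\in X$ converging to $\eta$.
Any two subsequences merge. So there is an increasing sequence $(i_n)$ such
that $|x^i|\ge n$ and $d(x^i(n),x^j(n))\le C_0+1$ for all $i,j\ge i_n$. By
\eqref{E:B1}, the paths $t\mapsto x^{i_n}(t)$, $0\le t\le n$, form a
bouquet. By \eqref{E:B2}, $(x^{i_n})$ converges in $\bcl X$ to the class
$\xi$ of this bouquet, so $\iota(\xi)=\eta$.
\end{proof}

\section{The shape of the compactification}\label{S:shape}

In this section $X$ is proper. Let $V\subset X$ be a \emph{net}: bounded
subsets of $V$ are finite, and every point of $X$ is within some fixed
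distance $a$ of $V$. The simplices of the Rips complex $P_D$ are the subsets
of $V$ of diameter at most $D$. Fix $D$ so large that $\d(t)+a\le t/200$ for
$t\ge D$, and put $P=P_D$. By the \emph{vertices} of a point of a complex,
we mean those of the smallest simplex containing it.

The contractibility in the next lemma is due to Zaremsky \cite{Za} for
groups acting on geodesic spaces; see also \cite{DMS}.

\begin{lem}\label{L:Rips}
For every $D'\ge D$, there is a retraction $P_{D'}\to P$ such that the
vertices of any point are within $11D'$ of the vertices of its image. In
particular, $P$ is contractible.
\end{lem}

\begin{proof}
We subdivide $P_{D'}$ in rounds, labeling each new vertex by a point of $V$.
Suppose that adjacent labels are within $t>D$ of each other; initially
$t=D'$. Call an edge long if its labels $x,y$ satisfy $d(x,y)>D\vee0.9t$.
Take the long edges in turn, perform a stellar subdivision at the midpoint
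of each, and label the new vertex by a point $z\in V$ within $a$ of
$m_{1/2}(x,y)$. The label $v$ of any neighbor of the new vertex is within
$t$ of both $x$ and $y$. So \eqref{E:CN} gives
$$ d(z,v)\le\sqrt{t^2-(0.45t)^2}+t/200<0.9t. $$
Thus no long edges are created, each simplex is subdivided finitely often,
and the round replaces $t$ by $D\vee0.9t$. The subcomplex $P$ is never
subdivided.

After finitely many rounds, the labels define a simplicial retraction onto
$P$. Every label in an original simplex is within $\sum_i0.9^iD'=10D'$ of
one of its vertices. Finally, each finite subcomplex of $P$ lies in a
simplex of some $P_{D'}$, and so is null-homotopic in $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:shape}]
We may assume that $X$ is unbounded. Let $P^+$ be the one-point
compactification of $P$, and let $\Omega=P^+\times\prod_mE$, with a product
metric. For $p=\sum t_vv\in P$, put $p_m=\sum t_vv_m$. We regard $\bP$ as a
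subspace of $\Omega$, sending $p\in P$ to $(p,(p_m))$ and $\xi\in\abd X$ to
$(\infty,(\xi_m))$. By Proposition~\ref{P:threads},
\begin{equation}\label{E:adjacent}
\|v_n-v^*_n\|\le\rho_n^\b\qquad
\text{for large $n$ and all adjacent vertices }v,v^*.
\end{equation}
So by Lemma~\ref{L:merge}(a), $p^i\to\xi$ if and only if the vertices of
$p^i$ tend to $\xi$ in $\acl X$. Hence $\bP$ is a metrizable
compactification of $P$.

Let $P(R)$ be the subcomplex spanned by the vertices with $|v|\le R$. Define
a continuous map $J_n:P\to\Omega$ by
$$ J_n(p)=\Bigl(p,\bigl(\textstyle\sum t_v\,q_{mn}v\bigr)_m\Bigr). $$
On $P(3\rho_n)$ this is the inclusion. We claim that every neighborhood of
$\bP$ in $\Omega$ contains $J_n(P)$ for large $n$. Otherwise there are
points $J_{n_i}(p^i)$ outside the neighborhood, with $n_i\to\infty$. Then
$p^i\notin P(3\rho_{n_i})$, so all vertices of $p^i$ lie in $A_{n_i}$. By
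\eqref{E:contract} and Lemma~\ref{L:merge}(b), a subsequence of
$(J_{n_i}(p^i))$ converges to a point of $\abd X$, a contradiction.

Next we define continuous maps $U_n:\bP\to P$ for large $n$. If
$\zeta\in\bP$, then $\dist(\zeta_n,V)<2\rho_n^\b$ by \eqref{E:adjacent}. Put
$D'=5\rho_n^\b$. Let $g(\zeta)\in P_{D'}$ have barycentric coordinates
proportional to $0\vee(2\rho_n^\b-\|\zeta_n-v\|)$, $v\in V$. Choose a
continuous $\chi:\bP\to[0,1]$ that equals $1$ on $P(2\rho_n)$ and vanishes
off $P(3\rho_n)$. Where $\chi(\zeta)>0$, the vertices of $\zeta$ are within
$D$ of $\zeta_n$. Therefore
$$ \chi(\zeta)\,\zeta+(1-\chi(\zeta))\,g(\zeta) $$
is a point of $P_{D'}$ depending continuously on $\zeta\in\bP$. Let
$U_n\zeta$ be its image under the retraction of Lemma~\ref{L:Rips}.

We claim that $J_nU_n$ converges uniformly to the inclusion of $\bP$ in
$\Omega$. It equals the inclusion on $P(2\rho_n)$. For any other $\zeta$,
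let $\eta=\zeta$ if $\zeta\in\abd X$, and otherwise let $\eta$ be a vertex
of $\zeta$. Then $|\eta|\ge\rho_n$. The vertices of $U_n\zeta$ are within
$O(\rho_n^\b)$ of $\eta_n$, so they lie in $A_n$ by \eqref{E:levels}. By
\eqref{E:contract} and \eqref{E:adjacent}, for $m<n$ the $m$th coordinates
of $J_nU_n\zeta$ and of $\zeta$ are both within $O(\rho_n^{\b-\g})$ of
$\eta_m$. Their coordinates in $P^+$ are both uniformly close to $\infty$.
This proves the claim.

Now let $h$ be a continuous map from $\bP$ to a finite polyhedron, and
extend it to a neighborhood of $\bP$ in $\Omega$. By the two claims,
$hJ_nU_n$ is defined for large $n$ and converges uniformly to $h$. So $h$ is
homotopic to a map that factors through the contractible space $P$, and
$\bP$ has trivial shape. Finally, the fibers of $U_n$ have diameters tending
uniformly to zero, so $\dim\bP\le\dim P$; compare Moran \cite{Mo}.
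\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:groups}]
Take $V$ to be an orbit. Then $P$ is finite dimensional, and $G$ acts on it
properly and cocompactly, so $H^*(G;\Z G)=H^*_c(P)$ \cite[VIII.7]{Br}. Since
$\bP$ is \v Cech acyclic, the exact sequence of $(\bP,\abd X)$ gives the
cohomology of $\abd X$, as in Bestvina and Mess \cite{BM}.

If $G$ is torsion-free, then $P/G$ is a finite classifying space. By
Theorem~\ref{T:main}(b), the action extends to $\bP$. By
Theorem~\ref{T:main}(a), it is small at infinity: the diameters in $\bP$ of
the translates of any compact subset of $P$ tend to zero. Carlsson and
Pedersen \cite{CP} prove that the assembly maps in nonconnective $K$-theory
and in $L^{-\infty}$-theory split for $\Z G$ whenever $BG$ is finite and
$EG$ has an equivariant compactification that is small at infinity and
contractible in the \v Cech sense. The last condition holds because $\bP$
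has trivial shape. The $L$-theory statement implies the Novikov conjecture.
\end{proof}

We end by showing that the power $\sigma$ cannot be replaced by an arbitrary
sublinear bound, whatever construction is used.

\begin{exa}\label{X:torus}
For $b\in\R$, let $\Sigma_b$ be the torus $\R^2/\Z^2$ with the flat metric
$$ g_b=4\pi^2\bigl((dx+b\,dy)^2+dy^2\bigr). $$
Its closed geodesics have length at least $2\pi$. So $\Sigma_b$ is CAT(1),
and its Euclidean cone is CAT(0) \cite[II.4.16, II.3.14]{BH}. Its isometry
type depends only on $b$ modulo $1$.

Let $b(r)=\log\log(e+r)$, and let $X$ be the completion of
$(0,\infty)\times\R^2/\Z^2$ with the metric $dr^2+r^2g_{b(r)}$. This is a
proper geodesic space. For each fixed $k$, the oscillation of $b$ on
$[R/k,kR]$ tends to zero as $R\to\infty$. Hence every asymptotic cone of $X$
is either $\R^3$ or the cone over some $\Sigma_b$, and $X$ is aCAT(0).

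Suppose $P$ has a metrizable compactification $\widehat P$ of trivial shape,
in which sets of diameter $o(R)$ at distance $R\to\infty$ from $o$ have
diameters tending to zero. Since $|dx|\to0$ as $r\to\infty$, the coordinate
$x$ extends affinely from distant vertices to a map $\hat x:W\cap P\to\R/\Z$.
Here $W$ is a closed neighborhood of $\widehat P\setminus P$ that meets $P$
in a subcomplex. Both $P$ and $\widehat P$ are acyclic, so excision gives
$$
\check H^1(W)\cong\check H^2(\widehat P,W)\cong H^2(P,W\cap P)
\cong H^1(W\cap P).
$$
Thus $\hat x$ is homotopic to the restriction of a continuous map
$h:W\to\R/\Z$.

Choose $r_n$ with $b(r_n)=n^2$. The loop $t\mapsto(r_n,-n^2t,t)$,
$0\le t\le1$, has length $2\pi r_n$. On an edge loop in $P$ that follows it,
$\hat x$ has degree $-n^2$, and hence so does $h$. But this edge loop can be
cut into $n$ arcs of diameter $O(r_n/n)=o(r_n)$. For large $n$, $h$ maps
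each arc into a half circle, so its degree is at most $n$ in absolute value.
This contradiction shows that $\widehat P$ does not exist.
\end{exa}

\end{document}
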